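# Exactly one contact 3-manifold of subexponential growth has positive entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alves and Meiwes conjectured that if all Reeb flows on a closed contact 3-manifold have positive topological entropy, then its fundamental group grows exponentially. We prove that the conjecture fails for exactly one contact manifold, a Stein fillable Nil manifold. In particular, every closed contact 3-manifold with finite fundamental group has a Reeb flow of zero entropy.

## 1. Introduction

Some contact structures force chaos, in the sense that each of their Reeb flows has positive topological entropy. In high dimensions this says little about the underlying manifold: Alves and Meiwes [AM] found such structures on all odd-dimensional spheres of dimension at least seven. In dimension three the known examples live on manifolds whose fundamental group grows exponentially, and it was conjectured in [AM] that this is unavoidable.

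We settle this conjecture by giving a counterexample and proving that there is no other. The counterexample is obtained by Legendrian surgery on five unknots, and its fundamental group has polynomial growth.

### 1.1. Basic notions

Manifolds are oriented and connected. Contact structures are positive and co-oriented, and all data are smooth. A contact form $\alpha$ has Reeb vector field $R$ and volume $\mathrm{Vol}(\alpha)=\int\alpha\wedge d\alpha$. A closed contact manifold $(M,\xi)$ has *positive entropy* if the Reeb flow of every contact form defining $\xi$, degenerate or not, has positive topological entropy.

Let $P$ be a pair of pants with boundary circles $c_1,c_2,c_3$, and let $\theta$ be the coordinate on $S^1=\mathbb R/\mathbb Z$. Write $h$ for the fibre class of $P\times S^1$, and put $T_i=c_i\times S^1$. A curve on $T_i$ in the class $nc_i-ph$ has *slope* $p/n$, so the fibre has slope $\infty$.

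For $m_i\in\mathbb Q\setminus\mathbb Z$, let $M(m_1,m_2,m_3)$ be the Seifert manifold obtained by gluing to each $T_i$ a solid torus with meridian of slope $m_i$. Its Euler number is $-\sum m_i$. Adding integers with sum zero to the $m_i$ does not change it.

### 1.2. Main results

**Conjecture 1.1** ([AM]). *The fundamental group of a closed contact 3-manifold with positive entropy has exponential growth.*

Consider the weighted tree

```
e1 (-3)
       \
        e0 (-2) --- e3 (-2) --- e4 (-2)
       /
e2 (-3)
```

Realize its plumbing link by oriented Legendrian unknots, with linking number $+1$ for adjacent vertices. Give $e_0,e_3,e_4$ the invariants $(tb,rot)=(-1,0)$. Give $e_1$ the invariants $(-2,+1)$ and $e_2$ the invariants $(-2,-1)$. Legendrian surgery produces a Stein fillable contact structure $\xi_{\rm ex}$ on
$$N=M\left(\tfrac23,\tfrac23,-\tfrac23\right).$$
This is a Nil manifold with $|H_1(N)|=18$. Its fundamental group has polynomial growth of degree four.

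**Theorem 1.2.**

*A) The contact manifold $(N,\xi_{\rm ex})$ has positive entropy.*

*B) Let $(M,\xi)$ be a closed contact 3-manifold whose fundamental group does not grow exponentially. If it is not contactomorphic to $(N,\xi_{\rm ex})$, then it has a Reeb flow of zero topological entropy.*

**Corollary 1.3.**

*A) Every closed contact 3-manifold with finite fundamental group has a Reeb flow of zero topological entropy.*

*B) Positive entropy does not pass to finite covers of contact 3-manifolds.*

We recall what was known. Positive entropy was proved for many unit cotangent bundles by Macarini and Schlenk [MS], and for further contact 3-manifolds by Alves [Al] and by Alves, Colin and Honda [ACH]. These proofs use exponential growth of a Floer-type homology. Côté extended the theorem of [AM] to $S^5$; see [GHS1, §1.3]. Colin, Dehornoy and Rechtman [CDR] proved that nondegenerate Reeb flows on irreducible non-graph manifolds have positive entropy.

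In the opposite direction, Geiges, Hedicke and Sağlam constructed Bott-integrable Reeb flows, which have zero entropy. They did so for all contact structures on $S^3$, $\mathbb{RP}^3$, $S^1\times S^2$ and $T^3$, and for circle-invariant structures [GHS1]. They also determined which overtwisted structures have such flows [GHS2]. We use this last result, so our contribution to statement B) is the tight case.

### 1.3. Invariant pairs of pants

An *invariant pair of pants* is a contact manifold
$$(P\times S^1,\ \ker(d\theta+\beta)),\qquad \beta\in\Omega^1(P),\quad d\beta>0 .$$
Its boundary tori carry linear characteristic foliations of slopes $x_i=\int_{c_i}\beta$, and $x_1+x_2+x_3>0$ by Stokes' theorem. Statement A) follows from the next two propositions and a computation of Euler classes.

**Proposition 1.4.** *Suppose that a contact structure on $N$ has a Reeb flow of zero entropy. Then, after an orientation preserving diffeomorphism of $N$, its restriction to $P\times S^1\subset N$ is an invariant pair of pants.*

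**Proposition 1.5.** *A tight contact structure on $N$ whose restriction to $P\times S^1$ is an invariant pair of pants is isotopic to one that is transverse to all Seifert fibres.*

For statement B) we look for an invariant pair of pants in a given tight Seifert manifold. It suffices that the three solid tori contain layers of one common sign whose widths add up to more than $1$. For $\xi_{\rm ex}$ the limiting widths add up to exactly $\frac23+0+\frac13=1$, for either sign. We shall see that this is the only place where the method fails.

Proposition 1.4 requires a Birkhoff section. These are known to exist for generic contact forms [CDHR, CM], but we must treat all forms, so we prove the version we need on rational homology spheres. Several ideas in that part are borrowed:

- The passage from linking numbers to sections is Schwartzman–Fried–Sullivan theory, as in [Ghy, Hr, CDHR].
- The relation between action and linking comes from [BHS].
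- Deforming a contact form and comparing Weyl laws is a method of Irie [Ir] and Hutchings [Hu2].

Section 2 finds closed orbits that link with a given invariant measure. Section 3 proves Proposition 1.4. Section 4 develops normal forms for tight structures and proves Proposition 1.5. Section 5 proves the main results.

## 2. Linking of invariant measures with closed orbits

In this section $M$ is a rational homology 3-sphere with a contact form $\alpha$, and $\mathrm{vol}=\alpha\wedge d\alpha$. An *invariant measure* is a finite positive measure $\mu$ preserved by the Reeb flow, and $\|\mu\|$ is its mass. A simple closed orbit $\gamma$ of period $T(\gamma)$ is also regarded as the invariant measure $dt$, of mass $T(\gamma)$.

For a 1-form $b$, define the vector field $V_b$ by $\iota_{V_b}\mathrm{vol}=db$. Then $\alpha+b$ is a positive contact form if and only if $(\alpha+b)(R+V_b)>0$. In that case its Reeb field is a positive multiple of $R+V_b$.

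### 2.1. Spectral invariants

We use Hutchings' spectral invariants $c_k(\alpha)\in(0,\infty)$, $k\ge1$; see [Hu1, Theorems 1.14 and 1.19]. They are invariant under strict contactomorphisms and have the following properties.

- $c_k(t\alpha)=t\,c_k(\alpha)$ for $t>0$, and $c_k(\alpha)\le c_k(e^F\alpha)$ for $F\geq0$. In particular $c_k(e^F\alpha)$ is continuous in $F$.
- $c_k(\alpha)$ is a finite sum of periods of closed orbits. The set of such sums has measure zero [Ir].
- $c_k(\alpha)^2/k\to2\mathrm{Vol}(\alpha)$ as $k\to\infty$. This Weyl law rests on [CHR].

**Lemma 2.1.** *Let $\alpha_s$, $s\in[0,\epsilon]$, be a path of contact forms with Reeb fields $R_s$.*

*a) If $\dot\alpha_s(R_s)\ge0$ for all $s$, then $c_k(\alpha_0)\le c_k(\alpha_\epsilon)$.*

*b) Let $\kappa\geq0$ and $A>e^{\kappa\epsilon}c_k(\alpha_0)$. Suppose that $\int_\gamma\dot\alpha_s\le\kappa\int_\gamma\alpha_s$ for all $s$ and all closed orbits $\gamma$ of $R_s$ of period at most $A$. Then $c_k(\alpha_\epsilon)\le e^{\kappa\epsilon}c_k(\alpha_0)$.*

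*Proof:* Gray's theorem gives an isotopy $\varphi_s$ with $\varphi_s^*\alpha_s=e^{F_s}\alpha_0$ and $\dot F_s=\dot\alpha_s(R_s)\circ\varphi_s$. This proves a).

For b), fix $s$ with $c_k(\alpha_s)<A$, and fix $\kappa'>\kappa$. Let $\mathcal P$ be the compact union of the closed orbits of $R_s$ of period at most $A$. A long time average $\bar H$ of $H=\dot\alpha_s(R_s)$ is less than $\kappa'$ on $\mathcal P$, and it has the form $\bar H=H+dG(R_s)$. Choose $H_1$ vanishing near $\mathcal P$ with $\bar H<\kappa'+H_1$ everywhere.

For small $t>0$, Moser's argument identifies $\alpha_{s+t}$ with $\alpha_{s+t}+t\,dG$. Gray's theorem identifies the latter with $e^{t\bar H+O(t^2)}\alpha_s$. Hence
$$c_k(\alpha_{s+t})\le e^{t\kappa'}c_k(e^{tH_1}\alpha_s).$$
For small $t$, the closed orbits of $e^{tH_1}\alpha_s$ of period at most $A$ lie near $\mathcal P$, so they are those of $\alpha_s$. Thus $c_k(e^{tH_1}\alpha_s)$ is a continuous function of $t$ with values in a null set, and it is constant.

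It follows that the upper right derivative of $\log c_k(\alpha_s)$ is at most $\kappa$ whenever $c_k(\alpha_s)<A$. This proves b). ∎

### 2.2. Linking forms

The *blow-up* of $M$ along a link of closed orbits replaces each orbit by its torus of normal directions. Use positively oriented tubular coordinates $(t,u,\vartheta)$, where $t$ is time along the orbit and $u$ is the radius. The new torus is then $\{u=0\}$. The Reeb flow extends smoothly to the blow-up. On the boundary it sends meridians to meridians, preserving their orientation. We keep the notation $R$ for the extended field.

Choose a metric with volume form $\mathrm{vol}$ for which $R$ is a unit normal to $\xi$. Since the Euler class is torsion, $\xi$ has a flat metric connection. So $TM$ has local orthonormal frames with third vector $R$, related by constant rotations about the third axis.

Let $\sigma$ be a non-negative 2-form on $S^2$ of integral one. We take its density to be invariant under these rotations and the antipodal map, positive on the equator, and zero near the poles. By radial projection, $\sigma$ defines a closed 2-form on the complement of the zero section in $TM$.

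Identify a neighbourhood of the zero section with a neighbourhood of the diagonal in $M\times M$ by
$$v\mapsto(x,y)=(\exp(-v/2),\exp(v/2)).$$
Let $\chi(|v|)$ be a cutoff with small support, equal to $1$ near the diagonal. The group $H^3(M\times M;\mathbb R)$ is spanned by the two pull-backs of $\mathrm{vol}$. So there is a smooth 2-form $\Omega'$ such that $d\Omega'+d\chi\wedge\sigma$ is a linear combination $\Theta$ of these pull-backs. Like $\sigma$, the form $\Omega'$ may be taken odd under exchange of the factors.

Fix a non-decreasing function $\psi$ which is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. For small $r>0$ put
$$\Omega_r=\psi(|v|/r)\,\chi\,\sigma+\Omega',\qquad \Omega_0=\chi\,\sigma+\Omega',$$
the second form being defined off the diagonal. Then
$$d\Omega_r=\varrho_r(v)\,dv_1\wedge dv_2\wedge dv_3+\Theta,$$
where $0\le\varrho_r\le Cr^{-3}$, and $\varrho_r$ has integral one and support in $\{|v|\le r\}$. For an invariant measure $\mu$, define a 1-form on $M$ by
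$$\beta_r^\mu(X)=\int_M\Omega_r\big((X,0),(0,R_y)\big)\,d\mu(y).$$

Fix finitely many flow boxes with coordinates $(t,z)\in\mathbb R\times\mathbb R^2$, in which $R=\partial_t$ and $\mathrm{vol}=dt\wedge dz_1\wedge dz_2$. Take the support of $\chi$ so small that every point lies well inside one of the boxes on this scale. In a box we have $\mu=dt\otimes\nu$ for a transverse measure $\nu$. The letter $C$ denotes constants depending only on $\alpha$ and these choices.

**Lemma 2.2.**

*a) For $r>0$ we have $V_{\beta_r^\mu}=\rho X$, where*
$$|X-R|\le Cr,\qquad 0\le\rho(t,z)\le Cr^{-2}\nu(B(z,Cr)),$$
*and $\int\rho\,\mathrm{vol}\to\|\mu\|$ as $r\to0$.*

*b) For $r\geq0$ and a vector $X$ at $(t,z)$ with $z$-component $X'$,*
$$\int\big|\Omega_r((X,0),(0,R_y))\big|\,d\mu(y)\le C\|\mu\|\,|X|+C\int_{|z'-z|>r/C}\frac{|\det(z'-z,X')|}{|z'-z|^2}\,d\nu(z').$$
*In particular $|\beta_r^\mu(R)|\le C\|\mu\|$.*

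*c) Suppose that $\mu$ gives no mass to any closed orbit. As $r\to0$, the functions $\beta^\mu_r(R)$ converge uniformly to $\beta_0^\mu(R)$, and $r\sup|\beta_r^\mu|\to0$.*

*d) For a simple closed orbit $\gamma$, the form $\eta_\gamma=\beta_0^\gamma$ on $M\setminus\gamma$ is closed and has period $1$ on the meridian. It extends smoothly to the blow-up along $\gamma$, and $\eta_\gamma(\partial_\vartheta)>0$ on the boundary.*

*Proof:* a) By Cartan's formula and the invariance of $\mu$, the form $d\beta^\mu_r$ is the $\mu$-integral of $\iota_{(0,R_y)}d\Omega_r$, restricted to the first factor. The term $\Theta$ contributes nothing. The other term is $\varrho_r(v)\,\iota_{R+O(|v|)}\mathrm{vol}$. Take $\rho=\int\varrho_r\,d\mu$.

b) Write $y=(t',z')$ and $w=z'-z$. Since $\sigma$ vanishes near the poles, $\Omega_r-\Omega'$ vanishes unless $|t'-t|\le C|w|$ and $|w|>r/C$.

We have $|\sigma_v(p,q)|\le C|\det(v,p,q)|/|v|^3$. In our case, up to a common linear isomorphism,
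$$v=y-x+O(|w|^2),\qquad p=-X+O(|w||X|),\qquad q=\partial_t+O(|w|).$$
So $\Omega_r-\Omega'$ contributes at most $C|\det(w,X')|/|w|^3+C|X|/|w|$ to the integrand. Integrate first in $t'$ and then against $\nu$.

c) A flow line of positive mass is closed, so $\nu$ has no atoms. The computation in b) gives
$$|\beta^\mu_r(R)-\beta^\mu_0(R)|\le C\nu(B(z,Cr)),\qquad r|\beta_r^\mu|\le Cr\|\mu\|+C\int\min\{1,r/|w|\}\,d\nu.$$
Both bounds tend to zero uniformly.

d) Closedness and the meridian period follow from a). Near $\gamma$, the singular part of the integral at $x=(t,u,\vartheta)$ runs over $y=\gamma(t+u\tau)$ with $\tau$ bounded. The vector $v/u$ is a smooth nowhere zero function of $(t,u,\vartheta,\tau)$ up to $u=0$. Hence the integral is smooth on the blow-up.

At $u=0$, the map $(\vartheta,\tau)\mapsto v/|v|$ is a diffeomorphism onto the sphere minus the poles, and each line $\vartheta=\mathrm{const}$ crosses the equator. Forms that are smooth on $M$ vanish on $\partial_\vartheta$ there. So $\eta_\gamma(\partial_\vartheta)$ has a constant sign, which is the sign of the period. ∎

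On the boundary torus, the time averages of $\eta_\gamma(R)$ converge uniformly to a constant $\omega(\gamma)$, by uniqueness of the rotation number. Define
$$\ell_\gamma(\mu)=\int_{M\setminus\gamma}\eta_\gamma(R)\,d\mu+\omega(\gamma)\,\mu(\gamma).$$
This is the integral of $\eta_\gamma(R)$ against any invariant lift of $\mu$ to the blow-up. By compactness of the set of lifts, $\ell_\gamma$ is weak-$*$ continuous. Lemma 2.2 b) and the symmetry of the kernel $\Omega_0((R_x,0),(0,R_y))$ give
$$|\ell_\gamma(\mu)|\le C\,T(\gamma)\|\mu\|,\qquad\text{and}\qquad \ell_\gamma(\mu)=\int_\gamma\beta_0^\mu(R)\,dt\quad\text{if }\mu(\gamma)=0. \tag{2.1}$$

### 2.3. Positive linking

**Proposition 2.3.** *For every invariant probability measure $\mu$ there is a simple closed orbit $\gamma$ with $\ell_\gamma(\mu)>0$.*

*Proof:* Suppose not. We construct a smoothed primitive $b$ of $\mu$, depending on $r$, and a 1-form $a$ independent of $r$. Adding $b$ to $\alpha$ will hardly increase $c_k$. Adding $a$ will increase the volume, and yet increase $c_k$ no more than $b$ does.

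Fix a small $\delta>0$. The symbol $o(1)$ refers to $r\to0$ with all other choices fixed.

**Step 1. A continuous linking density.** Write $\mu=\mu_0+\sum_{j\ge1}w_j\gamma_j$, where $\mu_0$ gives no mass to closed orbits. Discard a tail of the sum of mass at most $\delta$. The sum is now finite, $\|\mu\|\geq1-\delta$, and by (2.1) we have $\ell_\gamma(\mu)\le C\delta T(\gamma)$ for all $\gamma$.

Put $\beta_r=\beta_r^{\mu_0}$, $f_0=\beta_0(R)$ and $\omega_j=\omega(\gamma_j)$. The function $f_0$ is continuous by Lemma 2.2 c).

Let $\eta_j$ be a long time average of $\eta_{\gamma_j}$ under the flow, and put $\zeta_j=\eta_j-\omega_j\alpha$. Near the boundary torus of $\gamma_j$ we then have
$$|\zeta_j(R)|\le\delta T(\gamma_j),\qquad \zeta_j(\partial_\vartheta)>0 .$$
Choose a continuous function $f_j$ on $M$ that equals $\omega_j$ near $\gamma_j$ and is within $\delta T(\gamma_j)$ of $\eta_j(R)$ on $M\setminus\gamma_j$. Set $f=f_0+\sum w_jf_j$. Then
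$$|f|\le C,\qquad\int_Mf\,\mathrm{vol}\ge1-C\delta,\qquad\int_\gamma f\,dt\le C\delta T(\gamma)\ \text{ for all closed orbits }\gamma. \tag{2.2}$$
The last inequality follows from (2.1). For the middle one, Stokes' theorem gives $\int\eta_j\wedge d\alpha=T(\gamma_j)$ and $\int\beta_r\wedge d\alpha=\int\alpha\wedge d\beta_r\to\|\mu_0\|$.

**Step 2. The form $b$.** Put $r'=\big(r/(1+\sup|\beta_r|)\big)^{1/2}$. By Lemma 2.2 c), the numbers $r'$, $r/r'$ and $r'\sup|\beta_r|$ all tend to zero. Let $\psi_j=\psi(u/r')$ near $\gamma_j$, extended by $1$. Define the smooth form
$$b=\beta_r+\sum_jw_j(\omega_j\alpha+\psi_j\zeta_j).$$
Call a vector $X$ at $x$ *good* if $X=R+o(1)$ and $|b(X)-f(x)|\le C_0\delta$. Here $C_0$ is a sufficiently large constant of type $C$. Convex combinations of good vectors are good, and $R$ is good. We claim that
$$V_b=\lambda R+\sum_{j\ge0}\rho_jX_j,\qquad|\lambda|\le C,\quad\rho_j\ge0,\quad X_j\text{ good}. \tag{2.3}$$

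The term $\rho_0X_0$ comes from Lemma 2.2 a). It has $X_0=R+O(r)$, and $X_0$ is good because $r\sup|\beta_r|\to0$ and $|\psi_j\zeta_j|=O(1/r')$.

For $j\geq 1$ we have
$$d(\omega_j\alpha+\psi_j\zeta_j)=(1-\psi_j)\omega_j\,d\alpha+d\psi_j\wedge\zeta_j.$$
The first term contributes to $\lambda R$. The second corresponds to a non-negative multiple of
$$X_j=\partial_t-\frac{\zeta_j(\partial_t)}{\zeta_j(\partial_\vartheta)}\,\partial_\vartheta=R+O(r'),$$
supported where $r'/2\le u\le r'$. This vector is good because $\zeta_j(X_j)=0$, $f_j=\omega_j$ there, and $r'\sup|\beta_r|\to0$. This proves (2.3).

**Step 3. Adding an exact form to $b$.** Choose finitely many disjoint cylinders $I\times D$ well inside the flow boxes. We require that they avoid the $\gamma_j$, that they cover $M$ up to volume $\delta$, and that $f$ and $f_0$ oscillate by less than $\delta$ on each.

Choose cutoffs $\chi_1,\tilde\chi_1:I\to[0,1]$ with compact support in the interior. Let $\chi_1=1$ outside a fraction $\delta$ of $I$, and let $\tilde\chi_1=1$ on the support of $\chi_1$. Let $\nu$ be the transverse measure of $\mu_0$. Since it has no atoms,
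$$m(d)=d+\sup_z\int\min\{1,d/|z'-z|\}\,d\nu(z')$$
tends to zero with $d$. Fix $d$ such that $m(d)(1+\max|\tilde\chi_1'|)\le\delta$ in all the cylinders.

Fill all but a fraction $\delta$ of each $D$ by finitely many disjoint round disks $D'$ of radius at most $d$. Use polar coordinates $(u,\vartheta)$ on $D'$. Let $\chi_2(u)\in[0,1]$ be a cutoff with compact support that equals $1$ near the centre and outside a fraction $\delta$ of $D'$. Let $\tilde\chi_2(u)$ be a cutoff supported in the open punctured disk and equal to $1$ on the support of $\chi_2'$.

Let $\bar\beta(t,u)$ be the mean of $\beta_r(\partial_\vartheta)$ over the circle on which $t$ and $u$ are constant. Put
$$G(t,u,\vartheta)=\int_0^\vartheta\big(\bar\beta-\beta_r(\partial_\vartheta)\big)\,d\vartheta .$$
Along such a circle, the total variation of $\arg(z'-z)$ is at most $C\min\{1,d/|z'-z_0|\}$, where $z_0$ is the centre. So Lemma 2.2 b) gives
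$$|\bar\beta|+|G|\le Cm(d).$$

For $\partial\in\{\partial_t,\partial_u\}$ we have $\partial(\beta_r(\partial_\vartheta))=\partial_\vartheta(\beta_r(\partial))+d\beta_r(\partial,\partial_\vartheta)$. Therefore
$$|\partial G|\le\operatorname{osc}\beta_r(\partial)+2\oint|d\beta_r(\partial,\partial_\vartheta)|\,d\vartheta,$$
with the oscillation taken over the circle. By Lemma 2.2 a),
$$|d\beta_r(\partial_t,\partial_\vartheta)|\le Cr\rho_0u,\qquad|d\beta_r(\partial_u,\partial_\vartheta)|\le C\rho_0u,\qquad\oint r\rho_0\,u\,d\vartheta\le Cm(d).$$
Together with Lemma 2.2 c), this yields
$$|\partial_tG|+r|\partial_uG|+ru^{-1}|\partial_\vartheta G|\le C\delta+o(1).$$
Hence $d(\tilde\chi_1\tilde\chi_2G)$ has absolute value at most $C\delta+o(1)$ on both $R$ and $X_0$.

We add these exact forms to $b$, one for each $I\times D'$. This does not change $V_b$. After enlarging $C_0$, the vector $R$ is still good and (2.3) still holds. In addition, $b(\partial_\vartheta)$ is now bounded independently of $r$ on the support of $\chi_1\chi_2'$.

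**Step 4. The upper bound.** Let $\epsilon>0$ be small, independently of $r$, and let $s\in[0,\epsilon]$. By (2.3), $R+sV_b$ is a positive multiple of a good vector field $X$, and $(\alpha+sb)(X)\in[\frac12,2]$. So $\alpha+sb$ is a contact form.

Fix $k$ and put $A=2c_k(\alpha)$. Parametrize by $X$ the closed orbits of $\alpha+sb$ of period at most $A$. As $r\to0$, any sequence of such orbits has a subsequence converging uniformly to a closed orbit of $R$. Since $X$ is good and $f$ is continuous, (2.2) shows that for small $r$ all these orbits satisfy
$$\int b\le C\delta\int(\alpha+sb).$$
Lemma 2.1 b) gives, for $r$ small depending on $k$,
$$c_k(\alpha+\epsilon b)\le e^{C\delta\epsilon}c_k(\alpha). \tag{2.4}$$

**Step 5. The lower bound.** Put $\kappa=1+\sup|f|$. On each $I\times D'$ define
$$g=\Big(\kappa+\min_{I\times D}f-(C_0+1)\delta\Big)\chi_1(t)\chi_2(u),$$
and set $a=-\kappa\alpha+\sum g\,dt$. This form does not depend on $r$. By (2.2),
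$$a(R)\le f-(C_0+1)\delta,\qquad\int_Ma\wedge d\alpha\ge1-C\delta. \tag{2.5}$$
Moreover $V_a=-\kappa R+W$, where $W=\pm u^{-1}\partial_ug\,\partial_\vartheta$. By Step 3, the functions $\alpha(W)$, $a(W)$ and $b(W)$ are bounded independently of $r$.

Consider the path $\alpha_s=\alpha+\epsilon((1-s)a+sb)$ for $s\in[0,1]$. By (2.3), the kernel of $d\alpha_s$ is spanned by
$$V_s=\Lambda X+\epsilon(1-s)W,\qquad\Lambda\ge\tfrac12,\quad X\text{ good}.$$
By (2.5) we have $(b-a)(X)\ge\delta-o(1)$. Choose $\epsilon$ small, independently of $r$. Then, for small $r$, both $\alpha_s(V_s)$ and $(b-a)(V_s)$ are positive. So the $\alpha_s$ are contact forms, and Lemma 2.1 a) gives $c_k(\alpha+\epsilon a)\le c_k(\alpha+\epsilon b)$.

Combining this with (2.4) eliminates $r$:
$$c_k(\alpha+\epsilon a)\le e^{C\delta\epsilon}c_k(\alpha)\qquad\text{for all }k\text{ and all small }\epsilon.$$
By the Weyl law, $\mathrm{Vol}(\alpha+\epsilon a)\le e^{2C\delta\epsilon}\mathrm{Vol}(\alpha)$. Differentiating at $\epsilon=0$ gives $\int a\wedge d\alpha\le C\delta$. For small $\delta$ this contradicts (2.5). ∎

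## 3. From zero entropy to an invariant pair of pants

### 3.1. An open book transverse to the flow

**Lemma 3.1.** *Let $\alpha$ be a contact form on a rational homology sphere $M$. There are a link $L$ of closed orbits and a fibration $\pi:\hat M\to S^1$ of the blow-up along $L$, with connected fibres, such that $d\pi(R)>0$ on $\hat M$ and $d\pi(\partial_\vartheta)>0$ on $\partial\hat M$.*

*Proof:* The invariant probability measures form a compact convex set. By Proposition 2.3, finitely many of the open sets $\{\ell_{\gamma}>0\}$ cover it, say those of $\gamma_1,\dots,\gamma_l$. Its image under $(\ell_{\gamma_1},\dots,\ell_{\gamma_l})$ is compact, convex and disjoint from the closed negative orthant. Separating the two sets and perturbing, we find positive rational numbers $a_i$ with $\sum a_i\ell_{\gamma_i}>0$ on all invariant probability measures.

Let $L=\bigcup\gamma_i$ and $\eta=\sum a_i\eta_{\gamma_i}$. Then $\eta(R)$ has positive integral against every invariant probability measure on $\hat M$. So a long time average of $\eta$ is positive on $R$ everywhere. It is positive on $\partial_\vartheta$ along the boundary, because $\eta$ is and the flow preserves the oriented meridians. Its periods are rational, so a positive multiple of it is $d\pi$ for a fibration with connected fibres. ∎

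### 3.2. Proof of Proposition 1.4

We use the following standard facts [Ha, Sc]. The manifold $N$ is irreducible and contains no incompressible torus. Its Seifert fibration is unique up to isomorphism. Its fundamental group is not a free product of cyclic groups.

Let $\alpha$ be a contact form on $N$ whose Reeb flow has zero entropy, and take $L$ and $\pi$ from Lemma 3.1. We call the fibres of $\pi$ *pages*.

**Step 1. A decomposition along tori.** The flow on $\partial\hat N$ has zero entropy. By the variational principle, so does the flow on $\hat N$, and hence so does its return map to a page.

A surface homeomorphism whose Nielsen–Thurston form has a pseudo-Anosov component has positive entropy [FLP]. So the return map is isotopic to a map of finite order outside an invariant union of disjoint annuli, which we take to include a collar of the boundary. An annulus whose ends are exchanged can be subdivided so that its middle part is periodic.

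Suspending, we cut $N$ along tori into pieces of three kinds:

- solid tori around the components of $L$;
- thickened tori;
- pieces with a circle action that preserves $d\pi$ and is positively transverse to the pages.

**Step 2. The central piece.** Call a submanifold bounded by a torus *small* if it is a solid torus or lies in a ball. Every torus in $N$ separates and compresses, so it has a small side. It cannot have two small sides, since $\pi_1(N)$ would then be cyclic.

The dual graph of our decomposition is a tree. Orient each edge away from its small side, and let $Y_0$ be a sink. All components $E_j$ of the complement of $Y_0$ are small. Hence $Y_0$ is neither a solid torus nor a thickened torus, so it is a piece of the third kind. Its base is planar, because $H_1(N)$ is finite.

Suppose that some $E_j$ is a solid torus whose meridian is a fibre of $Y_0$. By van Kampen's theorem, $\pi_1(N)$ is then a free product of finite cyclic groups and of quotients of the other groups $\pi_1(E_i)$. These quotients inject into $\pi_1(N)$, so they are cyclic. This is impossible.

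The fibration of $Y_0$ therefore extends over all those $E_j$ that are solid tori, giving a Seifert manifold $Y_1$. Any remaining $E_j$ is the exterior of a nontrivial knot and has incompressible boundary. If there were one, $Y_1$ would have compressible boundary, so it would be a solid torus. Then $\partial E_j$ would have two small sides. We conclude that $Y_1=N$.

By uniqueness, this Seifert fibration is isomorphic to the given one. Choose a pair of pants in the regular part of the base of $Y_0$ whose complement in $S^2$ consists of three disks, each containing one cone point of $N$. Its preimage $Y\subset\operatorname{int}Y_0$ is carried equivariantly to $P\times S^1$ by an orientation preserving diffeomorphism of $N$.

**Step 3. Averaging.** Let $\bar\alpha$ be the average of $\alpha$ under the circle action near $Y$. Since $d\pi\wedge d\alpha>0$, also $d\pi\wedge d\bar\alpha>0$. We claim that there is a 1-form $\beta$ on $N$ with
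$$\beta=\bar\alpha\ \text{ near }Y,\qquad\beta=\alpha\ \text{ near }L,\qquad d\pi\wedge d\beta>0\ \text{ on }N\setminus L.$$

Let $\Sigma$ be a component of the part of a page outside $Y$. The integral of $\alpha$ over $\partial\Sigma\cap\partial\hat N$ does not change when the page moves. The integral of $\bar\alpha$ over $\partial\Sigma\cap\partial Y$ is the average of the corresponding integrals of $\alpha$ as the page moves. So the prescribed integral of $\beta$ over $\partial\Sigma$ is an average of $d\alpha$-areas, and it is positive.

The prescribed germ along $\partial\Sigma$ therefore extends over $\Sigma$ with positive differential in the interior. This can be done smoothly for nearby pages. The conditions are convex, so a partition of unity on $S^1$ gives $\beta$.

**Step 4. Gray stability.** Near $\partial\hat N$ we have $\alpha\wedge du\wedge d\pi>0$, because $d\pi(\partial_\vartheta)>0$. Let $\psi(u)$ be a non-decreasing cutoff that vanishes near $L$. Let it equal $1$ outside a thin neighbourhood of $L$ on which this inequality holds and $\beta=\alpha$.

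For $K\ge0$, the form $\alpha_K=\alpha+K\psi\,d\pi$ satisfies
$$\alpha_K\wedge d\alpha_K=\alpha\wedge d\alpha+K\psi\,d\pi\wedge d\alpha+K\psi'\,\alpha\wedge du\wedge d\pi>0 .$$
For large $K$, the forms $(1-s)\alpha+s\beta+K\psi\,d\pi$ are contact forms for all $s\in[0,1]$. Indeed, they equal $\alpha_K$ where $\psi<1$, and the term linear in $K$ dominates where $\psi=1$.

By Gray's theorem, $\ker\alpha$ is isotopic to a contact structure given on $Y$ by $\bar\alpha+K\,d\pi$. This form is invariant, and for large $K$ it is positive on the fibres. So it defines an invariant pair of pants. ∎

## 4. Tight contact structures on Seifert manifolds

### 4.1. Layers and solid tori

We use Giroux's theory of convex surfaces [Gi1]. The *slope* of a convex torus is that of its dividing curves. When comparing contact structures on manifolds with convex boundary, we first match the boundary foliations by the flexibility theorem.

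Our model is $\ker(d\theta+x\,dy)$ on $\mathbb R\times T^2$, with $T^2=\mathbb R^2/\mathbb Z^2$. For $s=p/n$ in lowest terms and small $\varepsilon>0$, the torus
$$\Sigma_s=\{x=s+\varepsilon\sin2\pi(n\theta+py)\}$$
is convex with two dividing curves of slope $s$. It is invariant under translations in the direction of that slope.

For $s<s'$, the region between $\Sigma_s$ and $\Sigma_{s'}$ is the *positive layer* from $s$ to $s'$. Reversing the co-orientation gives the *negative layer*. A *basic slice* is a layer between slopes adjacent in the Farey graph, in any linear coordinates on $T^2$.

Collapsing the curves of slope $m$ on $\{x=m\}$ turns $\{x\le m\}$ into the *standard solid torus* with meridian $m$. Its contact structure is transverse to the $\theta$-circles and to the core.

In the following facts all contact structures are tight and all boundaries are convex. Slopes are listed starting from the side of $P$. Statements (T1)–(T4) are part of the classification of Giroux [Gi2] and Honda [Ho1].

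**(T1)** A thickened torus can be cut along convex tori into basic slices and thickened tori with equal slopes on their two sides. A solid torus is the union of a thickened torus and a standard neighbourhood of a Legendrian core.

**(T2)** A thickened torus with boundary slopes $s,s'$ contains boundary-parallel convex tori with two dividing curves of every rational slope in $[s,s']$. For a solid torus with boundary slope $s$ and meridian $m$, the same holds for $[s,m)$, and slope $m$ does not occur. An interval whose left end exceeds its right end is understood to pass through $\infty$.

**(T3)** Consider a universally tight thickened torus with two dividing curves on each side and slopes $s<s'$, containing no boundary-parallel convex torus of slope $\infty$. It is either a positive or a negative layer, and not both. Every layer inside it has the same sign.

**(T4)** Consider a solid torus with two dividing curves of slope $s<m$. Let $s=s_0<\dots<s_k<m$ be the shortest increasing Farey path from $s$ to the meridian $m$. The solid torus consists of $k$ basic slices, from $s_{j-1}$ to $s_j$, and a standard neighbourhood of a Legendrian core. The signs of the slices determine it up to isotopy relative to the boundary. Signs within a continued fraction block can be permuted. If no sign is negative, it is the part of the standard solid torus bounded by $\Sigma_s$.

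**(T5)** Consider a circle bundle over a disk, an annulus, a pair of pants or a Möbius band. Suppose that the boundary foliation is invariant under rotation of the fibres and is divided by fibres. Then the contact structure is isotopic, relative to the boundary, to an invariant one.

For orientable bases, (T5) is proved in [Gi3, §4] and [Ho2, §4]. The Möbius band reduces to the disk. Cut along a vertical convex annulus bounded by Legendrian fibres. Its boundary has twisting zero, so its dividing curves are closed and vertical, and its characteristic foliation can be made invariant.

Finally, consider an invariant pair of pants with boundary slopes $x_i$. After a fibrewise rotation, a collar of $T_i$ is a region $\{x_i-\varepsilon'\le x\le x_i\}$ of the model. Choose rational numbers $s_i$ slightly less than $x_i$ and cut along the tori $\Sigma_{s_i}$. We call the result $Z$ a *convex core* with slopes $s_i$. Every rational triple with $s_1+s_2+s_3>0$ occurs.

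### 4.2. Reeb flows of zero entropy

**Lemma 4.1.** *Suppose that a closed tight contact manifold is cut by convex tori into pieces of the following kinds:*

- *circle bundles as in (T5), with vertical dividing curves;*
- *thickened tori and solid tori;*
- *convex cores of invariant pairs of pants.*

*Then it has a Reeb flow of zero entropy.*

*Proof:* By (T1) we may replace pieces of the second kind by basic slices and pieces of the first kind.

Cut each basic slice along a torus $\{x=\mathrm{const}\}$ of the model. Each half is invariant under the circle action along the dividing curves of its convex boundary. Likewise, cut each convex core along one such torus in each collar. Its central part is invariant under rotation of the fibres, and each outer part is invariant under the circle action along its dividing curves. The contact structure is $T^2$-invariant near all these new tori.

Thicken each convex cutting torus to a piece of the first kind, so that its neighbours can be given the boundary foliations of their models. Now apply (T5) to all pieces of the first kind. Across each convex torus the circle actions agree up to sign, and the invariant contact structures glue by the equivariant Moser argument.

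The manifold is thus a union of circle bundles with invariant contact structures, meeting along tori with $T^2$-invariant collars. Choose a contact form that is $T^2$-invariant on the collars, and average it over the fibres of each bundle. Its Reeb field is tangent to the tori, so the flow preserves each bundle.

On each bundle, or on a double cover, the flow commutes with a free circle action. The quotient is a flow on a compact surface and has zero entropy [Yo]. An extension by a compact group has the same entropy [Bo]. ∎

### 4.3. Normal forms

Let $Q$ be obtained from $P\times S^1$ by filling $T_1$ and $T_2$ with slopes $m_1=m_2=\frac12$. This is the twisted interval bundle over the Klein bottle. It is also a circle bundle over the Möbius band, whose fibre has slope $-1$ on $T_3$.

We consider tight contact manifolds of three types:

(a) $M(m_1,m_2,m_3)$;

(b) $P\times S^1$ with convex boundary, where $T_i$ has two dividing curves of finite slope $m_i$;

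(c) $Q$, for which $m_3$ is not defined.

A *Legendrian fibre* is a Legendrian regular fibre of a fibration isotopic to the given one. Its *twisting* is measured against the fibration framing. The next lemma is a standard normal form; compare [Wu, Gh, Ma].

**Lemma 4.2.** *There are disjoint convex tori $T_i'$ parallel to the $T_i$ with the following properties.*

*1) If some Legendrian fibre has twisting zero, all three have slope $\infty$.*

*2) Otherwise let $-n<0$ be the maximal twisting. Then the slopes are $p_i/n$, with*
$$p_1+p_2+p_3=-1.$$
*Put $I_i=[p_i/n,m_i)$ in cases (a) and (c), and $I_i=[p_i/n,m_i]$ in case (b). Whenever $m_i$ is defined, $T_i'$ has two dividing curves, and $I_i$ is a nonempty interval of $\mathbb R$ containing no fraction with denominator less than $n$. For $i=1,2$ we have $(p_i+1)/n\notin I_i$.*

*If $n=1$, the region $X$ bounded by the $T_i'$ is determined by the $p_i$, up to a contactomorphism isotopic to the identity.*

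*Proof:* In case 1), take convex tori through three parallel Legendrian fibres of twisting zero.

In case 2), take convex tori $T_1',T_2'$ through two parallel Legendrian fibres of twisting $-n$. Their dividing sets meet these fibres in $2n$ points. By maximality and Legendrian realization, this number cannot be reduced. So the slopes have the form $p_i/n$.

By (T2), every rational slope in $I_i$ is realized by a convex torus with two dividing curves. Slope $\infty$, or a denominator less than $n$, would give a Legendrian fibre of larger twisting. In particular $p_i/n$ is in lowest terms. Using (T2) again, we arrange that $T_i'$ has two dividing curves and that $p_i$ is as large as possible.

Join $T_1'$ and $T_2'$ by a vertical convex annulus $A$ with boundary on ruling curves. A boundary-parallel dividing arc on $A$ would give a Legendrian fibre of larger twisting. So all $2n$ arcs cross $A$. Let $X$ be a neighbourhood of $T_1'\cup A\cup T_2'$. Rounding edges, its third boundary component $T_3'$ has dividing set in the class $2(nc_3-p_3h)$, where $p_3=-1-p_1-p_2$. The argument for $I_1$ and $I_2$ applies to $I_3$ as well.

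If $n=1$, the annulus $A$ has two crossing arcs. Their winding is removed by sliding $T_1'$ along the fibres. The flexibility theorem then determines $X$. ∎

**Lemma 4.3.** *In cases (a) and (b), suppose that $n\ge2$ and $\sum m_i>0$. Then $p_i\equiv-1\pmod n$ for some $i$. Moreover $\lfloor m_j\rfloor=\lfloor p_j/n\rfloor$ for all $j$, and $\sum\lfloor m_j\rfloor=-2$.*

*Proof:* Choose integers $a_i,q_i$ with $a_in-p_iq_i=1$ and $0<q_i<n$. The fraction $a_i/q_i$ exceeds $p_i/n$ and does not lie in $I_i$, so $m_i\le a_i/q_i$. Therefore
$$0<\sum\frac{a_i}{q_i}=\frac1n\Big(\sum\frac1{q_i}-1\Big).$$

Suppose that all $q_i\ge2$. Up to order, the triple is then $(2,2,q)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. The bracket equals $\frac1q$, $\frac16$, $\frac1{12}$ or $\frac1{30}$ respectively. In each case $\sum a_i/q_i$ is an integer multiple of this number, which contradicts $n\geq2$. So some $q_i$ equals $1$, which means $p_i\equiv-1\pmod n$.

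The other two $p_j$ are nonzero modulo $n$, and their sum is divisible by $n$. So the fractional parts of the three numbers $p_j/n$ add up to $2-\frac1n$. Since $\sum p_j/n=-\frac1n$, their integer parts add up to $-2$. Finally $\lfloor p_j/n\rfloor=\lfloor m_j\rfloor$, because neither $I_j$ nor $\{m_j\}$ contains an integer. ∎

**Lemma 4.4.** *A convex core $Z$ with slopes $s_i$ is tight and has negative maximal twisting. Let $T_i'$ be the tori of Lemma 4.2 for $Z$, and let $s_i'>s_i$ be a rational slope in the collar of the invariant pair of pants. Then the region between $T_i'$ and $\Sigma_{s_i'}$ is a positive layer.*

*Proof:* Let $\tilde P$ be the universal cover of $P$. Every compact part of $\tilde P\times S^1$ embeds, fibres to fibres, in $\mathbb R^2\times S^1$ with the contact form $d\theta+\frac12(z_1dz_2-z_2dz_1)$. Thus the invariant pair of pants is universally tight.

A Legendrian fibre of twisting zero would lift to a Legendrian core of a large round solid torus in $\mathbb R^2\times S^1$. That solid torus has negative boundary slope and meridian $0$. A standard neighbourhood of the core would have slope $\infty$. By (T2), slope $0$ would occur between the two boundaries, contradicting tightness.

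The region between $T_i'$ and $\Sigma_{s_i'}$ is $\pi_1$-injective, hence universally tight. It contains no torus of slope $\infty$, and it contains the positive layer from $s_i$ to $s_i'$. Now apply (T3). ∎

### 4.4. Proof of Proposition 1.5

Let $\xi$ be as in the proposition. Let $V_i$ be the solid tori complementary to the invariant pair of pants, and let $Z$ be a convex core with slopes $s_i$.

Wu proved that a tight structure on $M(m_1,m_2,m_3)$ with $\sum\lfloor-m_i\rfloor\le-2$ has no Legendrian fibre of twisting zero [Wu, Theorem 1.4]. This applies to $N$. By (T2), and after shrinking the pair of pants slightly, we have $s_i<x_i<m_i$. Since $\sum s_i>0$, we obtain
$$0<s_1,s_2<\tfrac23,\qquad-\tfrac43<s_3<-\tfrac23 .$$
Apply Lemma 4.2 to $Z$, and let $V_i^+\supset V_i$ be the solid torus bounded by $T_i'$.

**Step 1. Replacing a solid torus.** Suppose that $p_i/n$ is joined to $m_i$ by an increasing Farey path with at most two edges. We claim that replacing $\xi|_{V_i}$ by the standard solid torus $\{x_i\le x\le m_i\}$ does not change the isotopy class of $\xi$.

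By Lemma 4.4, the solid torus $V_i^+$ has a collar which is a positive layer. By (T4), it has at most one basic slice. If it has one, then by (T2) this slice can be chosen to contain the collar or to lie inside it. So it is positive, by (T3). Hence $V_i^+$ is the part of the standard solid torus bounded by $\Sigma_{p_i/n}$.

After the replacement, $V_i^+$ is the union of the same positive layer and a standard solid torus, so it is again this model. The two structures are therefore isotopic relative to $\partial V_i^+$. This proves the claim.

**Step 2. The case $s_3\ge-1$.** Here $\sum\lfloor s_i\rfloor=-1$, so $n=1$ by Lemma 4.3. Thus $(p_1,p_2,p_3)=(0,0,-1)$. The Farey paths are $0,\frac12,\frac23$ for $i=1,2$, and $-1,-\frac23$ for $i=3$. By Step 1 we may make all three $V_i$ standard. The resulting contact structure is transverse to every fibre.

**Step 3. The case $s_3<-1$.** If $n=1$, then $p_1=p_2=0$ and $p_3=-1>s_3$, which is impossible. So $n\ge2$, and some $p_i$ is congruent to $-1$ modulo $n$.

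If $i\in\{1,2\}$, then $1-\frac1n=p_i/n<\frac23$. This forces $n=2$, and then $p_3$ is odd. In every case, therefore, $p_3\equiv-1\pmod n$. As $\lfloor p_3/n\rfloor=-2$, we get $p_3/n=-1-\frac1n$.

The slopes $-1-\frac1n,\ -1,\ -\frac23$ form a Farey path. By Step 1 we may make $V_3$ standard. The invariant pair of pants then extends into $V_3$ until its third slope exceeds $-1$, and Step 2 applies. ∎

## 5. Proofs of the main results

### 5.1. Proof of statement A) of Theorem 1.2

Let $g_0,\dots,g_4\in H_1(N)$ be the meridians of the five unknots. The linking matrix $B$ of the plumbing gives the relations
$$g_0=3g_1=3g_2=3g_4,\qquad g_3=2g_4,\qquad g_1+g_2=4g_4,$$
and hence $6g_4=0$. For a suitable orientation of the fibres, $g_0$ is the regular fibre, and $g_1,g_2,g_4$ are the exceptional fibres.

Suppose that $\xi$ is transverse to all fibres. Choose a vector field on the base with radial zeros at the three cone points and one saddle. It lifts to a section of $\xi$. So, up to sign, the Euler class of $\xi$ is Poincaré dual to
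$$g_1+g_2+g_4-g_0=2g_4=-(g_1+g_2).$$
By the rotation number formula [Go], the Euler class of $\xi_{\rm ex}$ is dual to $\pm(g_1-g_2)$.

The linking form of $N$ is $-B^{-1}$ modulo $\mathbb Z$. In the basis $e_0,\dots,e_4$ we have
$$B^{-1}(0,1,1,0,0)=-\tfrac13(3,2,2,2,1),\qquad B^{-1}(0,1,-1,0,0)=-\tfrac13(0,1,-1,0,0).$$
So $g_1+g_2$ has self-linking $\frac43\equiv\frac13$, while $g_1-g_2$ has self-linking $\frac23$. Orientation preserving diffeomorphisms preserve the linking form. Thus $\xi_{\rm ex}$ is not contactomorphic to a structure transverse to the fibres.

Since $\xi_{\rm ex}$ is Stein fillable, it is tight. By Propositions 1.4 and 1.5, it has no Reeb flow of zero entropy. ∎

### 5.2. Proof of statement B) of Theorem 1.2

By geometrization, $M$ is Seifert fibred over an orbifold of non-negative Euler characteristic; see [DC, Sc].

**The overtwisted case.** A *graph link* is a link whose exterior is a graph manifold. By [GHS2], an overtwisted structure has a Bott-integrable Reeb flow if its Euler class is dual to a graph link. Such flows have zero entropy [Pa].

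In a Seifert manifold, every class in $H_1$ is represented by a graph link. To see this, represent its image in the homology of the underlying base surface by disjoint simple closed curves missing the cone points. Lift them to the vertical tori or Klein bottles above them. What remains is a combination of fibres, represented by regular fibres and by torus links around the exceptional ones.

From now on $\xi$ is tight. Going through the possible base orbifolds, $M$ is one of the following:

1. a union of two solid tori, or a torus bundle;
2. a union of $Q$ with a solid torus or with a second copy of $Q$;
3. $M(m_1,m_2,m_3)$ with $\sum m_i\ne0$, where the denominators $(b_1,b_2,b_3)$ are $(2,3,b)$ with $3\le b\le6$, or $(2,4,4)$, or $(3,3,3)$.

**Case 1.** Cut along a convex Heegaard torus or a convex fibre, and apply Lemma 4.1.

**Case 2.** Apply Lemma 4.2 to each copy of $Q$. If there is a Legendrian fibre of twisting zero, the region bounded by $T_3'$ splits into two solid tori and a piece as in (T5).

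Otherwise $p_1=p_2=p$ is the largest integer with $p/n<\frac12$. If $n$ were even, the fraction $p/(n-1)$ would lie in $I_1$. So $n$ is odd, $p=(n-1)/2$ and $p_3=-n$. The dividing curves of $T_3'$ then have slope $-1$, so they are fibres of the fibration over the Möbius band. The region bounded by $T_3'$ is therefore a piece as in (T5).

The rest of $M$ is a solid torus or a thickened torus, and Lemma 4.1 applies.

**Case 3.** If there is a Legendrian fibre of twisting zero, Lemmas 4.2 and 4.1 apply directly. Suppose that the maximal twisting is $-n<0$.

**Step 1. We have $n=1$.** Since $m_i-p_i/n\ge1/(nb_i)$,
$$\sum m_i\ge\frac1n\Big(\sum\frac1{b_i}-1\Big)\ge0 .$$
Hence $\sum m_i>0$. If $n\ge2$, Lemma 4.3 would give $\sum m_i\le-2+\sum(1-1/b_i)\le0$. So $n=1$.

Thus $M=X\cup V_1\cup V_2\cup V_3$, where the solid torus $V_i$ has integer boundary slope $p_i$. Put $d_i=m_i-p_i>0$. Then $d_1,d_2<1$ and $\sum d_i>1$.

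**Step 2. A sufficient condition.** For $\epsilon=\pm$, let $w_i^\epsilon$ be the supremum of the numbers $s-p_i$ such that $V_i$ has a collar which is a layer of sign $\epsilon$ from $p_i$ to $s$. Set $w_i^\epsilon=0$ if there is no such collar. We claim that $\xi$ has a Reeb flow of zero entropy if
$$w_1^\epsilon+w_2^\epsilon+w_3^\epsilon>1\quad\text{for some sign }\epsilon. \tag{5.1}$$

Reversing the co-orientation if necessary, assume that $\epsilon=+$. Choose positive collars from $p_i$ to $s_i$ with $\sum s_i>0$, where an empty collar with $s_i=p_i$ is allowed. Let $Z$ be a convex core with slopes $s_i$.

Since $\sum\lfloor s_i\rfloor\ge-1$, Lemmas 4.4 and 4.3 show that $Z$ has maximal twisting $-1$. As $\lfloor s_i\rfloor=p_i$ for $i=1,2$, its normal form has the same integers $p_1,p_2,p_3$ as that of $M$. By Lemmas 4.2 and 4.4, $Z$ is the union of a copy of $X$ and positive layers from $p_i$ to $s_i$.

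So the union of $X$ with the three collars in $M$ is contactomorphic to $Z$. Its complement consists of three solid tori, and Lemma 4.1 proves the claim.

**Step 3. Checking the condition.** From (T2) and (T4) we read off the following facts.

- If $d_i=1/l$ for an integer $l$, there is no basic slice, and $w_i^\pm=d_i$.
- If $d_i>1/l$, some collar is a basic slice from $p_i$ to $p_i+1/l$. So $w_i^\epsilon\ge1/l$ for some $\epsilon$.
- If $d_i=\frac23$, there is one basic slice, and $w_i^\epsilon=\frac23$ for its sign $\epsilon$.
- If $d_i=\frac34$, there are two basic slices, in one continued fraction block. Either $w_i^\epsilon=\frac34$ for some $\epsilon$, or $w_i^\pm\ge\frac12$.

*Denominators $(2,3,b)$.* Here $w_1^\pm=\frac12$. If $d_2=\frac23$, then (5.1) holds. If $d_2=\frac13$, then $d_3>\frac16$, and so $d_3\ge\frac15$ because $b\le6$. For some $\epsilon$ the sum in (5.1) is then at least $\frac12+\frac13+\frac15>1$.

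*Denominators $(2,4,4)$.* Again $w_1^\pm=\frac12$. If $d_2=\frac14$, then $d_3\ge\frac34$, and for some $\epsilon$ the sum is at least $\frac12+\frac14+\frac12$. If $d_2=\frac34$ and $w_2^\epsilon=\frac34$ for some $\epsilon$, then (5.1) holds. Otherwise $w_2^\pm\ge\frac12$, and we choose $\epsilon$ with $w_3^\epsilon>0$.

*Denominators $(3,3,3)$.* Before applying Lemma 4.2, label the fibres so that $m_1\equiv m_2\pmod{\mathbb Z}$. Then $d_1=d_2$.

- If $d_1=d_2=\frac13$, then $d_3\ge\frac23$. For some $\epsilon$ the sum is at least $\frac13+\frac13+\frac12$.
- If $d_1=d_2=\frac23$ and the two basic slices have the same sign, the sum is at least $\frac43$ for that sign.
- If $d_1=d_2=\frac23$ and the signs are opposite, then $w_1^\epsilon+w_2^\epsilon\ge\frac23$ for both $\epsilon$. When $d_3\ge\frac23$, the sum is at least $\frac23+\frac12$ for some $\epsilon$.

**Step 4. The exception.** One possibility remains: $(d_1,d_2,d_3)=(\frac23,\frac23,\frac13)$, with opposite signs in $V_1$ and $V_2$. In this case $M=N$.

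After exchanging the labels $1$ and $2$ if necessary, the sign in $V_1$ is positive. The region $X$ is determined by Lemma 4.2, and the three solid tori are determined by (T4). So this possibility accounts for at most one contact manifold up to contactomorphism.

Every other contact manifold under consideration has a Reeb flow of zero entropy. By statement A), $(N,\xi_{\rm ex})$ has none. It is therefore the remaining one. ∎

### 5.3. Proof of Corollary 1.3

Statement A) follows from Theorem 1.2 B), since $\pi_1(N)$ is infinite.

For statement B), note that $N$ is finitely covered by a circle bundle over $T^2$. This bundle has nilpotent fundamental group and is not diffeomorphic to $N$. By Theorem 1.2 B), the lift of $\xi_{\rm ex}$ has a Reeb flow of zero entropy. ∎
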